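# The Alternation Hierarchy of First-Order Logic on Trees is Undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Counting the blocks of quantifiers in first-order sentences yields a hierarchy of regular languages with levels $\Sigma_k$, $\Pi_k$, $\mathcal{B}\Sigma_k$, and $\Delta_k$. Over words, this is essentially the dot-depth hierarchy, and decidability of all its levels has recently been announced. Over finite trees, Bojańczyk, Segoufin, and Straubing have shown that $\mathcal{B}\Sigma_1$ is decidable, and Bojańczyk and Segoufin have done the same for $\Delta_2$.

We show that the hierarchy over trees is undecidable. With the ancestor and child relations, no algorithm decides whether a regular tree language belongs to $\Sigma_k$, $\Pi_k$, $\mathcal{B}\Sigma_k$, or $\Delta_{k+1}$, for any fixed $k \geq 4$. Separation is undecidable for $k \geq 3$. With the ancestor relation alone, the same holds one level higher. The proof stores a computation in trees resembling the nested omega-terms which Kufleitner and Lauser used for the Trotter-Weil hierarchy.

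As applications, we transfer the result to binary trees, and we show that the alternation depth of a first-order tree language cannot be approximated within any factor below $3/2$.

## 1 Introduction

The fragment $\Sigma_k$ of first-order logic consists of the sentences with $k$ blocks of quantifiers, the first block being existential. Its *membership problem* asks whether a given regular language is definable in $\Sigma_k$. Its *separation problem* asks whether some $\Sigma_k$-definable language contains one given regular language and avoids another. Over finite words, Thomas related these fragments to the dot-depth hierarchy [16]. Place and Zeitoun showed that separation at one level helps to decide membership at the next [14]. A recent preprint announces a membership algorithm for every level of the dot-depth hierarchy [7].

The study of first-order definability over finite trees also goes back to Thomas [17]. Here, the published algorithms concern weak fragments. Membership is decidable for Boolean combinations of $\Sigma_1$-sentences [4] and for $\Delta_2 = \Sigma_2 \cap \Pi_2$ [3], both with the ancestor relation. For the former class, separation is decidable as well [8]. Membership is also decidable for first-order logic with successor only [1] and for two-variable logic with the ancestor and sibling orders [13]. These results leave open whether the alternation hierarchy over trees is decidable. To our knowledge, no level was known to be undecidable. The closest negative result we know of is Bojańczyk's theorem that separation by deterministic tree-walking automata is undecidable [2].

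We answer the question in the negative. The classes $\Sigma_k$, $\Pi_k$, $\mathcal{B}\Sigma_k$, and $\Delta_{k+1}$ have undecidable problems in the following cases (Corollaries 1 and 2).

| Trees and relations | Separation | Membership |
|---|---|---|
| unranked; ancestor and child | $k \geq 3$ | $k \geq 4$ |
| unranked; ancestor | $k \geq 4$ | $k \geq 5$ |
| binary; ancestor, left child, right child | $k \geq 4$ | $k \geq 5$ |

The first two lines remain true if we add the sibling order, the next-sibling relation, or the document order. All languages in our reduction are first-order definable. Thus we obtain no information on the membership problem for full first-order logic, and we make no claim about the levels below those in the table.

Our construction resembles one by Kufleitner and Lauser [9]. They describe the join levels of the Trotter-Weil hierarchy by the omega-terms

$$u_1 = z, \qquad u_{i+1} = (u_i x_i)^\omega \, u_i \, (y_i u_i)^\omega.$$

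Each term is flanked by large powers of extended copies of itself. Between such flanks, a rewriting step from one level of their hierarchy becomes valid at the next level [9, Lemma 6]. We build trees by a similar recursion, but we put every stage below a new node. This lets the recursion run for arbitrarily many stages while the level of the logic stays fixed. In place of the variables $x_i$ and $y_i$, the flanks receive marks. Each flank inherits the marks from the stages inside it, so the first marked position moves monotonically from stage to stage. We use this monotone map to compare consecutive rows of a tiling.

Three ingredients are borrowed. Lemma 3 is the forest version of the inequality of Pin and Weil for polynomial closure [12]. Lemma 7 is the usual way of gaining one alternation, as in Sipser's depth hierarchy [15]. Finally, our comparison of rows admits insertion errors, and we eliminate them by a decreasing space budget, as is done for faulty counter machines [11, 5].

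Our construction can be applied to its own output. Each application adds either two or three alternations, and it is undecidable which. This gives the inapproximability result in Section 7.2.

## 2 Preliminaries

**Trees and Forests.** All alphabets are finite, and they are part of the input of our decision problems. A *forest* is a nonempty finite sequence of trees. A *tree* is a letter $c$ or a term $c(f)$, where $f$ is the forest below the root. We write $f + g$ for the concatenation of forests and $N \cdot f$ for the concatenation of $N$ copies of $f$. The roots of a forest count as siblings. A *factor* of a forest is a nonempty sequence of consecutive siblings together with all their descendants. A *$c$-child* is a child with label $c$.

**Logic.** Variables range over nodes. Equality and the label predicates are always available. We write $x < y$ if $x$ is a proper ancestor of $y$. The *full signature* $\tau$ consists of:

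- the relations $<$, child, first child, next sibling, sibling order, and document order (preorder);
- the transitive closure $\sqsubset$ of the union of first child and next sibling;
- unary predicates for the roots, the first root, and the last root.

Let $\sigma \subseteq \tau$. The formulae in $\Sigma_0[\sigma] = \Pi_0[\sigma]$ are the quantifier-free ones. We let $\Sigma_{k+1}[\sigma]$ be the closure of $\Pi_k[\sigma]$ under $\wedge$, $\vee$, and $\exists$, and we define $\Pi_{k+1}[\sigma]$ dually. Up to equivalence, this agrees with the definition by quantifier prefixes. The *rank* of a formula is the nesting depth of its quantifiers.

We use the same symbols for the classes of tree languages defined by these formulae. The Boolean closure of $\Sigma_k$ is $\mathcal{B}\Sigma_k$, and $\Delta_k = \Sigma_k \cap \Pi_k$. We have

$$\Pi_k \subseteq \mathcal{B}\Sigma_k \subseteq \Delta_{k+1} \subseteq \Sigma_{k+1}.$$

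A sentence *separates* $K$ from $L$ if it is true on all trees in $K$ and false on all trees in $L$. Every first-order sentence can be effectively translated into a tree automaton.

Being a root and the child relation are definable in $\Pi_1[<]$. For $\sigma = \{<\}$ and $\sigma = \{<, \mathrm{child}\}$, we can say that the subtree at $x$ satisfies a given sentence by restricting all quantifiers to nodes $y \geq x$. This preserves $\Sigma_k[\sigma]$ and $\Pi_k[\sigma]$.

**Games.** For forests $f$ and $g$ we write $f \preceq_{k,r} g$ if every $\Sigma_k[\tau]$-sentence of rank at most $r$ which is true in $f$ is true in $g$. This is a preorder, and $f \preceq_{0,r} g$ always holds. For $k \geq 1$ it is characterized by the $r$-round Ehrenfeucht-Fraïssé game with at most $k$ phases. Spoiler plays in $f$ during the first phase, in $g$ during the second, and so on; phases may be empty. The same characterization applies to formulae with parameters. See [10] for background on such games.

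## 3 Replacing Factors

This section provides the rules by which we produce indistinguishable trees. The first one is a standard composition property.

**Lemma 1** *Let $f \preceq_{k,r} g$, and let $t'$ be obtained from a forest $t$ by replacing an occurrence of the factor $f$ by $g$. Let $\bar{x}$ be a tuple of nodes outside this occurrence. Every $\Sigma_k[\tau]$-formula of rank at most $r$ which is satisfied by $\bar{x}$ in $t$ is satisfied by $\bar{x}$ in $t'$. In particular, $t \preceq_{k,r} t'$.*

*Proof:* Both factors are nonempty, so the replacement does not change any atomic relation among the outer nodes. This proves the case $k = 0$.

For $k \geq 1$, Duplicator copies all moves on outer nodes, and she follows her strategy for $f \preceq_{k,r} g$ on inner nodes. The atomic relations among inner nodes are determined by those in the factor itself. The relations between an inner node and a given outer node only depend on whether the inner node is a root, the first root, or the last root of the factor. Her strategy preserves these three properties. □

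The next lemma lifts a replacement from level $k-1$ to level $k$, provided that there are many places to choose from.

**Lemma 2** *For every alphabet and all $k, r \geq 1$ there exists $p \geq 1$ with the following property. Let $g \preceq_{k-1,r} f$, and let some pairwise disjoint occurrences of the factor $f$ in a forest $t$ be partitioned into sets $F_1, \ldots, F_p$. Then, for some $i$, replacing all occurrences in $F_i$ by $g$ yields a forest $t'$ with $t \preceq_{k,r} t'$.*

*Proof:* Up to equivalence, there are finitely many $\Sigma_k[\tau]$-sentences of rank at most $r$. Write each of them as $\exists \bar{x}\, \psi$ with $\psi \in \Pi_{k-1}[\tau]$ of rank at most $r$. Let $p$ exceed the lengths of all these tuples $\bar{x}$.

One of these sentences, say $\exists \bar{x}\, \psi$, is equivalent to the conjunction of all those which are true in $t$. Fix witnesses $\bar{x}$ in $t$. There is a set $F_i$ whose occurrences contain no witness. Replace these occurrences by $g$ and call the result $t'$. If $\bar{x}$ satisfied $\neg\psi$ in $t'$, then repeated application of Lemma 1 would show that it satisfies $\neg\psi$ in $t$. Hence $t'$ satisfies $\exists \bar{x}\, \psi$. □

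**Lemma 3** *For every $r \geq 1$ there exists $N \geq 1$ such that for all $k \geq 1$ and all forests $f, g$ we have*

$$g \preceq_{k-1,r} f \quad \Rightarrow \quad N \cdot f \;\preceq_{k,r}\; N \cdot f + g + N \cdot f.$$

*Proof:* Choose $N$ such that all finite linear orders with at least $N$ elements, equipped with successor and endpoints, satisfy the same sentences of rank at most $r$. Then the same is true for all forests $N' \cdot f$ with $N' \geq N$: Duplicator selects a copy of $f$ by her strategy on the orders, and she takes the same node within this copy.

Let $p$ be given by Lemma 2. Applying that lemma to the $p$ middle copies in $(2N+p) \cdot f$ gives

$$N \cdot f \;\preceq_{k,r}\; (2N+p) \cdot f \;\preceq_{k,r}\; N' \cdot f + g + N'' \cdot f$$

for some $N', N'' \geq N$. By Lemma 1 we can replace $N'$ and $N''$ by $N$. □

## 4 Tilings and Tables

A *tiling system* $T$ consists of a finite set $C$ of tiles, relations $H, V \subseteq C \times C$, and subsets $C_{\mathrm{left}}$, $C_{\mathrm{right}}$, $C_{\mathrm{top}}$, $C_{\mathrm{bottom}}$ of $C$. A *rectangle* is a nonempty matrix over $C$ in which horizontal neighbors are in $H$, vertical neighbors are in $V$, and the tiles on each of the four borders belong to the corresponding subset. We only consider systems which have a rectangle of width $1$. The system is *total* if it has a rectangle of every width $n \geq 1$.

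**Lemma 4** *It is undecidable whether a tiling system is total.*

*Proof:* Consider a deterministic Turing machine, started on a blank tape which is infinite to the right. We may assume that it never leaves the tape, that its first move is to the right, and that it visits every tape square unless it halts.

In the usual encoding of computations by tiles, each row describes one step, see *e.g.* [6]. The border sets ensure that the first row starts from the initial configuration and that no head enters from outside. We add one bit which is constant along each row and which is set if and only if the head leaves this row through the right border. The tiles in which it is set form $C_{\mathrm{bottom}}$. A rectangle of width $n$ now exists if and only if the machine visits square $n+1$. Hence the system is total if and only if the machine does not halt. □

We write sequences of rectangles as words over an alphabet $\Gamma$. A letter of $\Gamma$ consists of a tile, a *parity* in $\{0,1\}$, and a subset of the *flags* left, right, top, and bottom. A flag is only allowed if the tile belongs to the corresponding border set.

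A *row* is a word in $\Gamma^+$ such that:

- exactly the first letter is flagged left, and exactly the last letter is flagged right;
- adjacent letters have tiles in $H$, have different parities, and agree on the flags top and bottom.

Accordingly, we speak of top rows and bottom rows. A *table* is a concatenation of rows in which the first row is a top row, every row following a bottom row is a top row, and the last row has length $1$.

Being a table is a local property. Call a letter *initial* if it is flagged left and top, and *final* if it is flagged left and right. There is a set of *admissible pairs* of letters such that a word is a table if and only if its first letter is initial, its last letter is final, and all pairs of adjacent letters are admissible.

Tables do not enforce the vertical constraints. For these we use the following notions. A letter is *exempt* if it is flagged both bottom and right. We write $c \to c'$ if $c$ and $c'$ have the same parity and, unless $c$ is flagged bottom, their tiles are in $V$. Let $u$ be a nonempty suffix of a row in a table, and let $w$ be the next row. A *matching* of $u$ into $w$ is a nondecreasing map from the non-exempt positions of $u$ to the positions of $w$ which respects $\to$. If there is no matching, then the factor $uw$ is a *defect*. Since parities alternate and only the last letter of $u$ can be exempt, every matching is injective.

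**Lemma 5** *Let $T$ be total and let $p \geq 1$. There exist a table $c_1 \cdots c_\ell$ whose first row has length $p$ and a nondecreasing map $\mu : \{1, \ldots, \ell\} \to \mathbb{N}$ with the following property. If $c_i$ is not exempt, then $\mu(i)$ is a position in the row after that of $i$, and $c_i \to c_{\mu(i)}$.*

*Proof:* Write down rectangles of widths $p, p-1, \ldots, 1$ row by row. Flag their borders, and let the parity of a letter be that of its column. Let $\mu(i)$ be $i$ plus the length of the row containing $i$. Row lengths drop by at most one, so $\mu$ is nondecreasing. If $c_i$ is not exempt, then $\mu(i)$ is the position in the same column of the next row. □

**Lemma 6** *Suppose $T$ has no rectangle of width $n \geq 2$. Every table whose first row has length at least $n+2$ has a defect of length at most $2n+1$ which avoids the first position.*

*Proof:* Let $w_1, w_2, \ldots$ be the rows. It suffices to find a defect $uw$ with $|u| \leq n+1$ and $|w| \leq n$. Assume there is none.

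Let $w_{j+1}$ be the first row of length less than $n$. Then $j \geq 1$, and the suffix of $w_j$ of length $\min\{|w_j|, n+1\}$ has a matching into $w_{j+1}$. This suffix therefore has at most $n-1$ non-exempt letters. It follows that $w_j$ is a bottom row of length exactly $n$.

Let $i \leq j$ be maximal such that $w_i$ is a top row. None of $w_i, \ldots, w_{j-1}$ is a bottom row, so these rows have no exempt letters. Each of them has length at least $n$. If one of them is followed by a row of length $n$, then it cannot have a suffix of length $n+1$. By downward induction they all have length $n$. The matchings between consecutive rows thus preserve columns, and $w_i, \ldots, w_j$ form a rectangle of width $n$. This is a contradiction. □

## 5 Switches

From now on, $\sigma$ is either $\{<\}$ or $\{<, \mathrm{child}\}$. We prove all upper bounds over $\sigma$ and all lower bounds over $\tau$.

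A *switch* is a pair $P = (P_0, P_1)$ of disjoint tree languages, given by first-order sentences over $\{<\}$. Let $d, e \geq 1$.

- The switch is *$d$-readable* if $P_0 \cup P_1 \in \Pi_{d+1}[\sigma]$ and some $\Sigma_d[\sigma]$-sentence separates $P_1$ from $P_0$.
- The switch is *$e$-opaque* if for every $r \geq 1$ there exist $t_0 \in P_0$ and $t_1 \in P_1$ with $t_0 \preceq_{e,r} t_1$.

If $P$ is $e$-opaque, then no $\Sigma_e[\tau]$-sentence separates $P_0$ from $P_1$. Neither property is affected by enlarging the alphabet.

The *lift* $P^\uparrow$ of a switch $P$ uses a new letter $\mathsf{b}$. Consider the trees $\mathsf{b}(t_1 + \cdots + t_q)$ with $q \geq 1$ and all $t_i \in P_0 \cup P_1$. Such a tree is in $P_1^\uparrow$ if some $t_i$ is in $P_0$, and otherwise it is in $P_0^\uparrow$.

**Lemma 7** *Let $P$ be a switch and let $j \geq 2$.*

1. *If $P$ is $e$-opaque, then $P^\uparrow$ is $(e+1)$-opaque.*
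2. *If $P_0 \cup P_1 \in \Pi_j[\sigma]$, then $P_0^\uparrow \cup P_1^\uparrow \in \Pi_j[\sigma]$.*
3. *If a $\Sigma_j[\sigma]$-sentence separates $P_0$ from $P_1$, then a $\Sigma_j[\sigma]$-sentence separates $P_1^\uparrow$ from $P_0^\uparrow$.*
4. *If $P$ is $d$-readable, then $P^\uparrow$ is $(d+1)$-readable and $P_0^\uparrow \in \Pi_{d+1}[\sigma]$.*

*Proof:* If $t_0 \preceq_{e,r} t_1$, then Lemmas 3 and 1 give

$$\mathsf{b}(N \cdot t_1) \;\preceq_{e+1,r}\; \mathsf{b}(N \cdot t_1 + t_0 + N \cdot t_1).$$

This shows (1). For (2) we say that the root has label $\mathsf{b}$, that there are at least two nodes, and that the subtree at every child of the root is in $P_0 \cup P_1$. For (3) we say that the subtree at some child of the root satisfies the given sentence.

For (4), negating the separating sentence shows that both (2) and (3) apply with $j = d+1$. The language $P_0^\uparrow$ is defined by the conjunction of the sentence from (2) and the negation of the sentence from (3). □

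Lifting increases both parameters by one. We now give a construction which increases $d$ by two if $T$ is not total, and which increases $e$ by three if $T$ is total.

Fix $T$ and $P$. Extend the alphabet of $P$ by a disjoint copy of $\Gamma$ and by four new letters $\mathsf{a}$, $\mathsf{g}$, $\mathsf{s}$, $\mathsf{m}$. A node with a label in $\Gamma$ is a *cell*, and we apply the terminology for letters of $\Gamma$ to cells.

- A node is *shaded* if it has an $\mathsf{s}$-child which has a child whose subtree is in $P_1$.
- A node is *marked* if it has an $\mathsf{m}$-child which has a child whose subtree is in $P_1$.
- A cell is *active* if neither the cell nor any of its ancestors is shaded.
- A cell is *lit* if it has a $\mathsf{g}$-child which is not shaded.
- A node with label $\mathsf{a}$ is *dead* if all its children are shaded.

A tree is *valid* if the subtree at every child of a node with label $\mathsf{s}$ or $\mathsf{m}$ is in $P_0 \cup P_1$. Let $L_0$ consist of the valid trees with the following properties.

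**(A1)** The root is an initial cell which is not shaded. If $x$ is a cell, then every child of an $\mathsf{a}$-child of $x$ is a cell $x'$, and the labels of $x$ and $x'$ form an admissible pair. Every cell without $\mathsf{a}$-children is final.

**(A2)** Every active cell is lit and has no dead $\mathsf{a}$-child.

**(A3)** Let $x < y \leq z$ be cells. Suppose $x$ is shaded, is not exempt, and has no shaded proper ancestor. Suppose further that $z$ is flagged right and that $y$ is the only cell flagged left with $x < y \leq z$. Then some cell $v$ with $y \leq v \leq z$ is marked, and the topmost such cell satisfies $x \to v$.

Let $L_1$ consist of the valid trees with the following properties.

**(B1)** Every active cell which has an $\mathsf{a}$-child has a dead $\mathsf{a}$-child.

**(B2)** For every active cell $z$ which is flagged right, some cell $x \leq z$ is not lit.

The intuition is as follows. By (A1), branches spell tables. By (A3), a topmost shaded cell points to a position in the next row, namely the first marked one. To pass unnoticed from $L_0$ to (B1), every active cell below the root needs shaded siblings which look like it, except for additional marks. This forces the pointers to form matchings. To pass unnoticed to (B2), the first row has to be long.

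All these conditions are first-order. Moreover, $L_0$ and $L_1$ are disjoint. Indeed, the root of a tree in $L_0$ is active and lit. If it has an $\mathsf{a}$-child, then it violates (B1), and otherwise it is final and violates (B2). Thus $L = (L_0, L_1)$ is a switch, and it is computable from $T$ and $P$.

**Lemma 8** *If $T$ is total and $P$ is $e$-opaque, then $L$ is $(e+2)$-opaque.*

*Proof:* Fix $r$ and write $\preceq_k$ for $\preceq_{k,r}$. We use Lemma 1 without further mention. Let $N$ be given by Lemma 3, and let $p$ be given by Lemma 2 for $k = e+2$. Let $c_1 \cdots c_\ell$ and $\mu$ be given by Lemma 5 for this $p$. Choose $t_0 \in P_0$ and $t_1 \in P_1$ with $t_0 \preceq_e t_1$, and set

$$U = N \cdot \mathsf{g}(\mathsf{s}(t_1)), \qquad W = U + \mathsf{g}(\mathsf{s}(t_0)) + U, \qquad E = \mathsf{s}(t_0) + \mathsf{m}(t_0) + W.$$

Lemma 3 shows $U \preceq_{e+1} W$.

We define trees $X_i$ and $Z_i$ for $i = \ell, \ldots, 1$. Let $X_\ell = c_\ell(E)$, and for $i < \ell$ let

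$$X_i = c_i(E + A_i) \quad \text{with} \quad A_i = N \cdot \mathsf{a}(N \cdot Z_{i+1} + X_{i+1} + N \cdot Z_{i+1}).$$

The root of $X_i$ has *index* $i$, and a cell with $j$ cells above it has index $i+j$. The tree $Z_i$ is a copy of $X_i$ in which the root is shaded and all cells of index at least $\mu(i)$ are marked. This is done by replacing $t_0$ by $t_1$ below the relevant $\mathsf{s}$-child and $\mathsf{m}$-children, wherever it has not yet been replaced. In particular,

$$X_i \preceq_e Z_i.$$

We claim $X_1 \in L_0$. Validity and (A1) are clear. The active cells are the roots of those copies of the $X_i$ which do not lie inside a copy of some $Z_j$. They satisfy (A2). Since $\mu$ is nondecreasing, downward induction shows that all marked cells of $X_i$ have index at least $\mu(i)$. Hence the marked cells of $Z_i$ are exactly those of index at least $\mu(i)$. A shaded cell of index $i$ without shaded proper ancestors is the root of an unchanged copy of $Z_i$. Thus (A3) follows from Lemma 5.

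Next, we insert dead nodes. Let $Y_\ell = X_\ell$, and for $i < \ell$ let

$$Y_i = c_i\big(E + B_i + \mathsf{a}(N \cdot Z_{i+1}) + B_i\big) \quad \text{with} \quad B_i = N \cdot \mathsf{a}(N \cdot Z_{i+1} + Y_{i+1} + N \cdot Z_{i+1}).$$

We show $X_i \preceq_{e+2} Y_i$ by downward induction. Let $i < \ell$. From $X_{i+1} \preceq_e Z_{i+1}$ and Lemma 3 we get

$$\mathsf{a}(N \cdot Z_{i+1}) \;\preceq_{e+1}\; \mathsf{a}(N \cdot Z_{i+1} + X_{i+1} + N \cdot Z_{i+1}).$$

A second application of Lemma 3, followed by the induction hypothesis, yields

$$A_i \;\preceq_{e+2}\; A_i + \mathsf{a}(N \cdot Z_{i+1}) + A_i \;\preceq_{e+2}\; B_i + \mathsf{a}(N \cdot Z_{i+1}) + B_i.$$

This completes the induction. The tree $Y_1$ is valid and satisfies (B1).

For $1 \leq i \leq p$ let $F_i$ consist of the occurrences of $W$ directly below the active cells of index $i$ in $Y_1$. All these occurrences are pairwise disjoint. Since $U \preceq_{e+1} W$, Lemma 2 gives some $i \leq p$ such that replacing the occurrences in $F_i$ by $U$ yields a tree $Y$ with $Y_1 \preceq_{e+2} Y$. This tree is still valid and satisfies (B1). None of its active cells of index $i$ is lit. Every cell which is flagged right has index at least $p$, so (B2) holds. Hence $Y \in L_1$ and $X_1 \preceq_{e+2} Y$. □

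**Lemma 9** *Let $P$ be $d$-readable, where $d \geq 2$ or $\mathrm{child} \in \sigma$. Then $L_0 \cup L_1 \in \Pi_{d+3}[\sigma]$. If $T$ is not total, then a $\Sigma_{d+2}[\sigma]$-sentence separates $L_0$ from $L_1$.*

*Proof:* By assumption, the child relation is definable both in $\Sigma_d$ and in $\Pi_d$. Validity is in $\Pi_{d+1}$. On valid trees, the test for $P_1$ in the definitions of shaded and marked can be replaced by the $\Sigma_d$-sentence which separates $P_1$ from $P_0$. On valid trees we therefore have the following bounds.

| Property | Fragment |
|---|---|
| shaded, marked | $\Sigma_d$ |
| active | $\Pi_d$ |
| lit | $\Sigma_{d+1}$ |
| dead, (A1) | $\Pi_{d+1}$ |
| (A2), (A3) | $\Pi_{d+2}$ |
| (B1), (B2) | $\Pi_{d+3}$ |

This proves the first statement.

Suppose now that $T$ has no rectangle of width $n \geq 2$. A *pattern* is a nonempty word over $\Gamma$ of length at most $2n+1$ with a set of distinguished positions. A node $x_1$ *realizes* a pattern $c_1 \cdots c_q$ if there is a path $x_1, y_1, x_2, \ldots, y_{q-1}, x_q$ such that:

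- each node of the path is a child of the preceding one;
- $x_j$ has label $c_j$ and $y_j$ has label $\mathsf{a}$;
- $x_j$ is marked whenever $j$ is distinguished.

Other cells of the path may be marked, too. Hence realizing a pattern is a $\Sigma_d$-property. Call a node *exposed* if some pattern is realized by one of its children, but by none of its shaded children. There are finitely many patterns, so this is a Boolean combination of $\Sigma_d$-properties. An exposed node is not dead.

Consider the following two sentences.

- $\varphi_1$: Some active cell has an $\mathsf{a}$-child, and all its $\mathsf{a}$-children are exposed.
- $\varphi_2$: Some active cell $z$ is flagged right, there are at most $n+1$ cells $x \leq z$, and all of them are lit.

We have $\varphi_1 \in \Sigma_{d+2}$. Quantifying the at most $n+1$ cells existentially gives $\varphi_2 \in \Sigma_{d+1}$. By (B1) and (B2), both sentences are false on $L_1$. It remains to show that $\varphi_1 \vee \varphi_2$ is true on $L_0$.

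Assume that both sentences are false on a tree in $L_0$. We construct a path $x_1, y_1, x_2, \ldots, x_\ell$ from the root $x_1$ such that all $x_i$ are active cells. If $x_i$ has no $\mathsf{a}$-child, we stop. Otherwise, since $\varphi_1$ is false, it has an $\mathsf{a}$-child $y_i$ which is not exposed. By (A2), the node $y_i$ has a child $x_{i+1}$ which is not shaded. By (A1), all children of $y_i$ are cells. Hence $y_i$ is not shaded, and $x_{i+1}$ is an active cell.

By (A1), the labels $c_1 \cdots c_\ell$ of the $x_i$ form a table. All $x_i$ are lit and $\varphi_2$ is false, so the first row has length at least $n+2$. Let $uw$ be a defect as in Lemma 6. Let $u$ occupy the positions $i_0, \ldots, i_1$ and let $w$ occupy the positions $i_1+1, \ldots, i_2$. We have $i_0 \geq 2$. For a set $D$ of positions of $w$, let $\pi(i, D)$ be the pattern $c_i \cdots c_{i_2}$ in which the positions coming from $D$ are distinguished.

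By downward induction we define sets

$$\emptyset = D_{i_1+1} \subseteq D_{i_1} \subseteq \cdots \subseteq D_{i_0}$$

of positions of $w$ such that some child of $y_{i-1}$ realizes $\pi(i, D_i)$. For $i = i_1+1$, this child is $x_i$.

Let now $i_0 \leq i \leq i_1$. Some child of $y_i$ realizes $\pi(i+1, D_{i+1})$, and therefore $x_i$ realizes $\pi(i, D_{i+1})$. Since $y_{i-1}$ is not exposed, some shaded child $x$ of $y_{i-1}$ also realizes $\pi(i, D_{i+1})$. Fix a path from $x$ which witnesses this. Let $D_i$ consist of all positions of $w$ whose cell on this path is marked. Then $D_{i+1} \subseteq D_i$, and $x$ realizes $\pi(i, D_i)$.

The cell $x$ has no shaded proper ancestor. If $c_i$ is not exempt, then we can apply (A3) to $x$ and the cells at the positions $i_1+1$ and $i_2$ of the chosen path. We obtain $D_i \neq \emptyset$ and $c_i \to c_{\min D_i}$. The sets $D_i$ shrink as $i$ grows, so $i \mapsto \min D_i$ is nondecreasing on the non-exempt positions of $u$. It is thus a matching of $u$ into $w$, which contradicts the choice of $uw$. □

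**Proposition 1** *From a tiling system $T$ and a switch $P$ one can compute a switch $P^T$ with the following properties.*

1. *If $T$ is total and $P$ is $e$-opaque, then $P^T$ is $(e+3)$-opaque.*
2. *If $T$ is not total and $P$ is $d$-readable, where $d \geq 2$ or $\mathrm{child} \in \sigma$, then $P^T$ is $(d+2)$-readable.*

*Proof:* Let $P^T = L^\uparrow$. The first statement follows from Lemma 8 and Lemma 7(1). The second follows from Lemma 9, using Lemma 7(2) with $j = d+3$ and Lemma 7(3) with $j = d+2$. □

## 6 Undecidability of the Levels

Iterating Proposition 1 gives our main result.

**Theorem 1** *Let $h \geq 1$. Let $k_0 = 2h+1$ if $\sigma = \{<, \mathrm{child}\}$, and let $k_0 = 2h+2$ if $\sigma = \{<\}$. For every $k \geq k_0$ and every tiling system $T$ one can compute disjoint first-order definable tree languages $K_0$ and $K_1$ such that:*

1. *If $T$ is total, then no $\Sigma_{k+h}[\tau]$-sentence separates $K_0$ from $K_1$. In particular, $K_0 \notin \Sigma_{k+h}[\tau]$.*
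2. *If $T$ is not total, then a $\Pi_k[\sigma]$-sentence separates $K_0$ from $K_1$. If moreover $k > k_0$, then $K_0 \in \Pi_k[\sigma]$.*

*Proof:* Over the alphabet $\{0,1\}$, let $P_1$ consist of the trees which contain the letter $1$, and let $P_0$ be its complement. This switch is $1$-readable. It is $1$-opaque because Lemmas 3 and 1 give

$$0(N \cdot 0) \;\preceq_{1,r}\; 0(N \cdot 0 + 1 + N \cdot 0).$$

If $\sigma = \{<\}$, then we lift it once, so that it becomes $2$-readable and $2$-opaque.

Now apply Proposition 1 a total of $h$ times. The result is $(k_0+h)$-opaque if $T$ is total, and it is $k_0$-readable otherwise. Let $(K_0, K_1)$ be obtained by $k - k_0$ further lifts. Both statements follow from Lemma 7(1) and (4). □

**Corollary 1** *Let $\rho \subseteq \tau$ be a signature containing $<$, and let $\mathcal{C}$ be one of the classes $\Sigma_k[\rho]$, $\Pi_k[\rho]$, $\mathcal{B}\Sigma_k[\rho]$, and $\Delta_{k+1}[\rho]$.*

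1. *Separation by $\mathcal{C}$ is undecidable for $k \geq 4$, and membership in $\mathcal{C}$ is undecidable for $k \geq 5$.*
2. *If $\rho$ contains the child relation, then separation is undecidable for $k \geq 3$, and membership is undecidable for $k \geq 4$.*

*This holds even if the input languages are given by first-order sentences.*

*Proof:* Let $\sigma = \rho \cap \{<, \mathrm{child}\}$ and apply Theorem 1 with $h = 1$. The last three classes satisfy $\Pi_k[\sigma] \subseteq \mathcal{C} \subseteq \Sigma_{k+1}[\tau]$. For $k \geq k_0$, some language in $\mathcal{C}$ therefore separates $K_0$ from $K_1$ if and only if $T$ is not total. For $k > k_0$, we have $K_0 \in \mathcal{C}$ if and only if $T$ is not total. Lemma 4 gives undecidability. The statements for $\Sigma_k[\rho]$ follow from those for $\Pi_k[\rho]$ by complementation. □

**Remark 1** *The languages $K_0$ and $K_1$ are invariant under permuting siblings. Hence, for the signatures $\{<\}$ and $\{<, \mathrm{child}\}$, Corollary 1 also holds over unordered trees.* ◇

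## 7 Applications

Theorem 1 leaves room between its two cases, both in the signature and in the number of alternations. The first kind of room lets us pass to binary trees. The second one rules out approximation algorithms.

### 7.1 Binary Trees

In a *binary tree*, every node has an optional left child and an optional right child. The signature consists of the two child relations and the ancestor relation.

**Corollary 2** *Over binary trees, the classes $\Sigma_k$, $\Pi_k$, $\mathcal{B}\Sigma_k$, and $\Delta_{k+1}$ have undecidable separation for $k \geq 4$ and undecidable membership for $k \geq 5$.*

*Proof:* Reading left child as first child and right child as next sibling identifies binary trees with forests. The signature of binary trees becomes $\beta = \{\mathrm{first}, \mathrm{next}, \sqsubset\} \subseteq \tau$. Let $\sqsubseteq$ be the reflexive closure of $\sqsubset$. In every forest, $x < y$ is equivalent to each of the formulae

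$$\exists z\, \big(\mathrm{first}(x,z) \wedge z \sqsubseteq y\big) \qquad \text{and} \qquad x \sqsubset y \,\wedge\, \forall z\, \big(\mathrm{next}(x,z) \Rightarrow z \not\sqsubseteq y\big).$$

Thus every $\Pi_k[<]$-sentence with $k \geq 1$ is equivalent to a $\Pi_k[\beta]$-sentence. Among forests, the trees are defined by $\exists x \forall y\, (x \leq y)$, which is in $\Pi_k[<]$ for $k \geq 3$. Hence both cases of Theorem 1 for $\sigma = \{<\}$ carry over to binary trees, and we conclude as in Corollary 1. □

### 7.2 Approximating the Alternation Depth

Fix a signature $\rho \subseteq \tau$ containing $<$. The *alternation depth* $\operatorname{ad}(K)$ of a first-order definable tree language $K$ is the least $k$ such that $K \in \mathcal{B}\Sigma_k[\rho]$.

**Corollary 3** *Let $1 \leq \alpha < 3/2$ and $\gamma \geq 0$. There is no algorithm which, given a first-order sentence over $\rho$ defining a tree language $K$, computes an integer between $\operatorname{ad}(K)$ and $\alpha \cdot \operatorname{ad}(K) + \gamma$.*

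*Proof:* Choose $h \geq 1$ with $\alpha(2h+3) + \gamma < 3h+3$, and apply Theorem 1 with $\sigma = \{<\}$ and $k = 2h+3$. If $T$ is not total, then $\operatorname{ad}(K_0) \leq 2h+3$. If $T$ is total, then $K_0$ is not in $\Sigma_{3h+3}[\tau]$. This class contains $\mathcal{B}\Sigma_{3h+2}[\rho]$, and so $\operatorname{ad}(K_0) \geq 3h+3$. The output of the algorithm on $K_0$ would thus be at least $3h+3$ if and only if $T$ is total. This contradicts Lemma 4. □

## References

[1] M. Benedikt and L. Segoufin. Regular tree languages definable in FO and in FO$_{mod}$. *ACM Trans. Comput. Log.*, 11(1), 2009.

[2] M. Bojańczyk. It is undecidable if two regular tree languages can be separated by a deterministic tree-walking automaton. *Fundam. Inform.*, 154, 2017.

[3] M. Bojańczyk and L. Segoufin. Tree languages defined in first-order logic with one quantifier alternation. *Log. Methods Comput. Sci.*, 6(4), 2010.

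[4] M. Bojańczyk, L. Segoufin, and H. Straubing. Piecewise testable tree languages. *Log. Methods Comput. Sci.*, 8(3), 2012.

[5] S. Demri and R. Lazić. LTL with the freeze quantifier and register automata. *ACM Trans. Comput. Log.*, 10(3), 2009.

[6] P. van Emde Boas. The convenience of tilings. In *Complexity, Logic, and Recursion Theory*. Marcel Dekker, 1997.

[7] *Every level of the dot-depth hierarchy is decidable.* Preprint, arXiv:2612.46894.

[8] J. Goubault-Larrecq and S. Schmitz. Deciding piecewise testable separability for regular tree languages. In *ICALP 2016*.

[9] M. Kufleitner and A. Lauser. The join levels of the Trotter-Weil hierarchy are decidable. In *MFCS 2012*. Lemma numbers refer to the arXiv version of April 2012.

[10] L. Libkin. *Elements of Finite Model Theory*. Springer, 2004.

[11] R. Mayr. Undecidable problems in unreliable computations. *Theor. Comput. Sci.*, 297, 2003.

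[12] J.-É. Pin and P. Weil. Polynomial closure and unambiguous product. *Theory Comput. Syst.*, 30(4), 1997.

[13] T. Place and L. Segoufin. Deciding definability in $\mathrm{FO}^2(<_h, <_v)$ on trees. *Log. Methods Comput. Sci.*, 11(3), 2015.

[14] T. Place and M. Zeitoun. Going higher in first-order quantifier alternation hierarchies on words. *J. ACM*, 66(2), 2019.

[15] M. Sipser. Borel sets and circuit complexity. In *STOC 1983*.

[16] W. Thomas. Classifying regular events in symbolic logic. *J. Comput. Syst. Sci.*, 25(3), 1982.

[17] W. Thomas. Logical aspects in the study of tree languages. In *CAAP 1984*.
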